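\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\d{\partial}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cP{\mathcal{P}}
\def\g{\mathfrak{g}}

\begin{document}
\title{Convergence and divergence in deformations of\\ Poisson pencils}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} Deformations of a semisimple Poisson pencil of hydrodynamic type are formal series in $\epsilon$, classified up to Miura transformations by their central invariants. We study their convergence. In the holomorphic setting every Miura class has a representative whose $k$-th term is at most $C^{k+1}k!$. Our main result is a trichotomy: if some representative grows more slowly than factorially, then the pencil carries a finite crystallographic root system and its dispersion relation is rational, trigonometric or elliptic. The elliptic case does not occur for convergent pencils.

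We deduce that the only nontrivial convergent scalar pencils are those of the KdV, Camassa--Holm and Volterra hierarchies, and that an exact pencil in $n$ components with a polynomial central invariant of degree greater than $n$ diverges in all Miura coordinates. Among Fano manifolds of positive dimension with semisimple quantum cohomology, only $\mathbb P^1$ has a convergent Dubrovin--Zhang pencil. Among isolated hypersurface singularities, only the simple ones do.

\section{Introduction}\label{intro}
The classification programme of Dubrovin and Zhang \cite{DZ} deals with Poisson pencils $P_\lambda=P_2-\lambda P_1$ of the form
\begin{equation}\label{PP}
P_a=\omega_a+\sum_{k\ge1}\epsilon^kP_a^{[k]},\qquad
P_a^{[k]}=\sum_{l=0}^{k+1}A_{(a)k,l}(u,u_x,\dots,u_{(l)})\,\d_x^{k+1-l}.
\end{equation}
Here $\omega_\lambda=\omega_2-\lambda\omega_1$ is a semisimple pencil of hydrodynamic type in $n$ components, and $A_{(a)k,l}$ is a matrix of differential polynomials of degree $l$, with $\deg u_{(s)}=s$. Pencils are considered up to Miura transformations
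$$\tilde u=F_0(u)+\sum_{k\ge1}\epsilon^kF_k(u,u_x,\dots,u_{(k)}),\qquad \deg F_k=k,$$
with $F_0$ invertible. In this paper all coefficients are holomorphic in $u$.

The formal theory is complete. A Miura class is determined by $\omega_\lambda$ and by $n$ functions $c_i(u^i)$, the central invariants \cite{LZ,DLZ}, and every choice of these functions occurs \cite{LZ2,CPS}. For $n=1$ there is also a construction to all orders by Yang and Zagier \cite{YZ}. Arsie and Lorenzoni \cite{AL} found normal forms, to all orders, for exact pencils with polynomial central invariants and for homogeneous pencils. They asked how to pass from constant central invariants to polynomial ones, and observed that the examples known to them with non-constant central invariants all come from the $r$-KdV-CH hierarchy.

These results do not say whether \eqref{PP} is more than a formal series. The classical examples consist of differential or difference operators. For a general pencil, such as the one attached to the Gromov--Witten theory of $\mathbb P^2$, one would like to know whether the series converges on analytic functions, at least after a Miura transformation. That transformation may itself be divergent, so the problem cannot be settled by estimating one representative. To our knowledge it has not been treated in the literature.

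We call a Miura class \emph{convergent} if it has a convergent representative. We call it \emph{factorially divergent} if, in every representative, the $k$-th term exceeds $\delta^kk!$ for some $\delta>0$ and infinitely many $k$ (see Definition \ref{growth}). Our results are as follows.
\begin{enumerate}
\item Every class has a representative whose $k$-th term is at most $C^{k+1}k!$ (Theorem \ref{existence}). It is constructed from the Virasoro bracket by a Birkhoff factorization in $\lambda$.
\item If a class is not factorially divergent, then the zeros of its symbol give a finite crystallographic root system (Theorem \ref{rootsystem}), and its dispersion relation is rational, trigonometric or elliptic (Theorem \ref{trichotomy}). If the class is convergent, only the first two cases occur. No assumption is made on $n$, on the central invariants, or on exactness or homogeneity.
\item For $n=1$ the nontrivial convergent classes are exactly those of KdV, Camassa--Holm and Volterra (Theorem \ref{scalar}).
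\item An exact pencil with a polynomial central invariant of degree greater than $n$ is factorially divergent (Theorem \ref{exact}). The $r$-KdV-CH hierarchy attains degree $n$.
\item The topological deformation of a semisimple Frobenius manifold is factorially divergent unless the symmetrized Stokes matrix is positive semidefinite (Theorem \ref{stokes}). This decides the question for Fano manifolds and for singularities (Corollaries \ref{fano} and \ref{sing}).
\end{enumerate}
By 1, the factorial rate in 4 and 5 is exact.

Several ingredients are borrowed. The dispersion relation was used as a Miura invariant in \cite{DLZ}; see also \cite{AL2}. Reducing a pencil by $\lambda$-dependent transformations and studying them near $\lambda=u^i$ goes back to \cite{DZ}. The Lie algebra on the kernel of $P_\lambda$ is an infinite-dimensional version of the one in \cite{BI}, and we use root strings as in \cite{Kac,AABGP}. Our norms are a variant of those in \cite{BK}. The trichotomy is named after that of Belavin and Drinfeld \cite{BD}, which we do not use. The step that links these ideas is an area estimate (Lemma \ref{area}), which turns the linearity of the pencil in $\lambda$ into a bound on root strings.

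The paper is organized as follows. Section \ref{secdisp} gives a local form of the dispersionless pencil, and Section \ref{secgrowth} introduces the orders of growth. In Section \ref{seccentral} we construct the deformations and compute their dispersion relation. Section \ref{secmain} contains the trichotomy. It is applied to scalar and exact pencils in Section \ref{secexact}, and to Frobenius manifolds in Section \ref{secfrob}. Section \ref{conclusions} lists what remains open.

\section{The dispersionless case}\label{secdisp}
In canonical coordinates $u^1,\dots,u^n$, the bracket $\omega_\lambda$ is the Dubrovin--Novikov bracket of the flat contravariant metric
$$g_\lambda^{ij}=f^i(u)(u^i-\lambda)\,\delta_{ij},\qquad f^i\neq0,\quad u^i\ne u^j\ \ (i\neq j).$$
The symbol $d$ always denotes the differential in $u$ at fixed $\lambda$, and we write $(p,q)=g_\lambda(dp,dq)$. A function $p$ is \emph{flat} if $dp$ is parallel for $g_\lambda$.

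\begin{lemma}\label{local}
Fix $u_0$. There are disjoint small discs $D_i$ centred at $u_0^i$ and a neighbourhood $U$ of $u_0$, on which $u^i\in\frac12D_i$, with the following property. For $\lambda$ near $\overline{D_i}$ there are coordinates $(w_i,z_i^2,\dots,z_i^n)$ on $U$, holomorphic in $(\lambda,u)$, in which $g_\lambda={\rm diag}(4w_i,1,\dots,1)$. The function $w_i$ vanishes only for $\lambda=u^i$, and
\begin{equation}\label{wi}
w_i=4(u^i-\lambda)/f^i+O\big((u^i-\lambda)^2\big).
\end{equation}
Up to sign, $p_i=\sqrt{w_i}$ is the only flat function with $(p_i,p_i)=1$ that changes sign when $\lambda$ goes around $u^i$.
\end{lemma}
\begin{proof}
Put $u^i=\lambda+t^2$. The covariant metric becomes
$$\frac{4\,dt^2}{f^i}+\sum_{j\ne i}\frac{(du^j)^2}{f^j(u^j-\lambda)}.$$
Near $t=0$ it is holomorphic, nondegenerate, flat and invariant under $t\mapsto-t$. Take orthonormal flat coordinates $(p_i,z_i^2,\dots,z_i^n)$ centred at $t=0$, $u^j=u_0^j$, whose axes at that point are the coordinate axes. They depend holomorphically on $\lambda$. The involution is an isometry fixing the centre, so $p_i$ is odd in $t$ and the $z_i^j$ are even. Hence $w_i=p_i^2$ and the $z_i^j$ are holomorphic coordinates in $u$. On $t=0$ we have $p_i=0$, so $(p_i,p_i)=1$ gives $(\d_tp_i)^2=4/f^i$. This is \eqref{wi}. The last claim holds because the flat functions are the affine combinations of $p_i$ and the $z_i^j$.
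\end{proof}

\section{Orders of growth}\label{secgrowth}
For a differential polynomial $F$, let $\|F\|$ be the supremum of $|F|$ over $u\in U$ and $|u^i_{(s)}|\le s!$, $s\ge1$. For a differential operator $A$, let $\|A\|$ be the supremum of $|A\psi|$, where in addition $|\psi_{i,(s)}|\le s!$ for $s\ge0$.

\begin{definition}\label{growth}
A series $\sum\epsilon^kF_k$ of differential polynomials of degree $k$, or of operators as in \eqref{PP}, is
\begin{itemize}
\item \emph{convergent} if $\|F_k\|\le C^{k+1}$ for some $C$;
\item \emph{subfactorial} if $(\|F_k\|/k!)^{1/k}\to0$;
\item \emph{Gevrey} if $\|F_k\|\le C^{k+1}k!$ for some $C$.
\end{itemize}
A Miura class of pencils is \emph{convergent} if it has a convergent representative on some nonempty open set. It is \emph{factorially divergent} if it has no subfactorial representative on any nonempty open set.
\end{definition}

The first notion has its natural meaning. If $P$ is convergent, then $P(u)\psi$ converges for small $\epsilon$ whenever $u(x)$ and $\psi(x)$ are analytic germs. Conversely, suppose that the latter holds. By Baire's theorem, $|P^{[k]}\psi|\le C^{k+1}$ for all $k$ on some ball in the space of bounded sequences $(u_{(s)}/s!,\psi_{(s)}/s!)$. Now $P^{[k]}\psi$ is a polynomial of degree at most $k+2$ in all variables except $u$. So the bound extends to the unit ball, with a larger $C$ and a smaller $U$.

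For $\tau>0$, let $B_\tau$ be the space of series $y=\sum y_{kj}\epsilon^kx^j$ with
$$|y|_\tau=\sum|y_{kj}|\,\tau^k\frac{j!}{(k+j)!}<\infty .$$
For $s_1,\dots,s_m\ge0$ with sum $s$ we have
\begin{equation}\label{product}
\Big|\prod_{a}\frac{(\epsilon\d_x)^{s_a}y_a}{s_a!}\Big|_\tau\le\frac{\tau^s}{s!}\prod_a|y_a|_\tau .
\end{equation}
It is enough to check this on monomials. The operator $\epsilon\d_x$ either kills a monomial or multiplies its norm by $\tau$. Write $M(\mathbf k)=(\sum k_a)!/\prod k_a!$, so that $M(\mathbf k+\mathbf j)\ge M(\mathbf k)M(\mathbf j)$. For monomials $\epsilon^{k_a}x^{j_a}$ with $k_a\ge s_a$, the norm of the product divided by the product of the norms is $M(\mathbf j)/M(\mathbf k+\mathbf j)\le1/M(\mathbf k)\le1/M(\mathbf s)$. This proves \eqref{product}. In particular $B_\tau$ is a Banach algebra.

\begin{lemma}\label{gevrey}
Let $F=\sum\epsilon^kF_k$ with $\deg F_k=k$.
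\begin{enumerate}
\item If $F$ is Gevrey near $u_0$, there is $r>0$ such that, for all small $\tau$, $F$ is a bounded holomorphic map on the ball $|y-u_0|_\tau<r$ of $B_\tau^n$, and $|F(y)-F_0(y)|_\tau=O(\tau)$ uniformly.
\item If $F$ is bounded on such a ball for some $r$ and $\tau$, then $F$ is Gevrey near $u_0$.
\item Locally in $u$, the Gevrey property is preserved by composition, linearization, products and adjoints of operators, inversion of Miura transformations, and integration over a bounded time of vector fields of order $O(\epsilon)$. The bounds are uniform in parameters ranging over compact sets.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The polynomial $F_k$ is a sum of at most $(2n)^k$ monomials in the variables $u^i_{(s)}/s!$. By Cauchy's inequalities, their coefficients are bounded by $\|F_k\|$. Take $r\le1$ such that $U$ contains the polydisc of radius $2r$ about $u_0$. Then \eqref{product} gives $|\epsilon^kF_k(y)|_\tau\le2^n(2n\tau)^k\|F_k\|/k!$, and we sum over $k$.

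2. Take $y=\sum_{s\le k}\theta^su_{(s)}x^s/s!$, with $|u-u_0|<r/2$, $|u_{(s)}|\le s!$ and $\theta$ small and fixed. The coefficient of $\epsilon^kx^0$ in $F(y)$ is $\theta^kF_k$. Hence $\|F_k\|\le{\rm const}\cdot(\tau\theta)^{-k}k!$.

3. Regard an operator as a series in $(u,\psi)$ that is linear in $\psi$; a shift of $k$ by one does not affect the Gevrey property. Compositions and products are covered by 1 and 2, and linearizations by Cauchy's inequalities. By 1, a series of order $O(\epsilon)$ has size and Lipschitz constant $O(\tau)$ on a smaller ball. So inverses and flows are obtained by contraction in $B^n_\tau$, and they agree with the unique formal solutions. Finally, write the $k$-th term of an operator as $\sum_sA_s\d_x^s/s!$. Its adjoint sends $\psi$ to $\sum_s(-\d_x)^s(A_s^T\psi)/s!$. Cauchy's inequalities in $x$, on a disc of fixed small radius, show that passing to the adjoint costs a factor $C^{k+1}$ on a smaller $U$.
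\end{proof}

\section{Central invariants and the dispersion relation}\label{seccentral}
At a constant $u$, the \emph{symbol} $\cP_\lambda=\cP_2-\lambda\cP_1$ is defined by
$$\epsilon P_\lambda(e^{\xi x/\epsilon}\psi)=e^{\xi x/\epsilon}\,\cP_\lambda(\xi,u)\psi,\qquad\psi\in\C^n .$$
It satisfies $\cP_\lambda=\xi g_\lambda+O(\xi^2)$ and $\cP_\lambda(-\xi)^T=-\cP_\lambda(\xi)$. We write
\begin{equation}\label{Delta}
\Delta(\lambda,\xi,u)=\det\cP_\lambda=\Delta_0(\xi,u)\,\chi(\lambda,\xi,u),\qquad\chi=\prod_{i=1}^n\big(\lambda-\lambda_i(\xi,u)\big),
\end{equation}
where $\Delta_0=\det(-\cP_1)$. The equation $\chi=0$ is the \emph{dispersion relation}. A Miura transformation replaces $\cP_\lambda(\xi)$ by $L(\xi)\cP_\lambda(\xi)L(-\xi)^T$ with $L(0)$ invertible. So the even series $\lambda_i$ are Miura invariants. The central invariants are given by
$$\lambda_i=u^i+3c_i(u^i)f^i(u)\,\xi^2+O(\xi^4).$$
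We use the following result of \cite{LZ,DLZ}: \emph{$c_i$ depends only on $u^i$, and two deformations of $\omega_\lambda$ with the same central invariants are Miura equivalent.}

Our local model is the Virasoro bracket $\Pi_s=4w\d_x+2w_x+s\epsilon^2\d_x^3$.

\begin{lemma}\label{vir}
There is a Miura transformation $G_s:w\mapsto w+\sum_{k\ge1}s^k\epsilon^{2k}G_{2k}$ that takes $\Pi_0$ to $\Pi_s$. Its coefficients are single-valued on $w\neq0$, and it is Gevrey, uniformly for $w$ and $s$ in compact subsets of $\C^*$ and $\C$.
\end{lemma}
\begin{proof}
Miura's map $w=p^2+t\epsilon p_x$ takes $\d_x$ to $\Pi_{-t^2}$, since
$$(2p+t\epsilon\d_x)\,\d_x\,(2p-t\epsilon\d_x)=4w\d_x+2w_x-t^2\epsilon^2\d_x^3.$$
Near $w\ne0$ it has two inverses, $p(w;t)=\sqrt w+O(\epsilon)$ and $-p(w;-t)$. They are Gevrey by Lemma \ref{gevrey}. Differentiating in $t$, we see that both $Y=\epsilon\d_xp(w;t)$ and $Y=-\epsilon\d_xp(w;-t)$ satisfy
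$$\d_t\Pi_{-t^2}+{\rm Lie}_Y\Pi_{-t^2}=0.$$
So does their mean, which is single-valued in $w$ and odd in $t$. Its flow from time $0$ to time $t$ takes $\Pi_0$ to $\Pi_{-t^2}$. This flow is Gevrey, even in $t$, and depends on $t$ and $\epsilon$ only through $t\epsilon$. We put $s=-t^2$.
\end{proof}

\begin{theorem}\label{existence}
Let $c_i$ be holomorphic near $u_0^i$, for $i=1,\dots,n$. Near $u_0$ there is a Gevrey deformation of $\omega_\lambda$ with $P_1=\omega_1$ and with central invariants $c_i$.
\end{theorem}
\begin{proof}
For $\lambda$ near $\overline{D_i}$, let $Q_i(\lambda)$ be the Poisson operator that equals
$$\Pi_{48c_i(\lambda)}\oplus\d_x\oplus\dots\oplus\d_x$$
in the coordinates of Lemma \ref{local}. Written in the coordinates $u$, it is holomorphic in $\lambda$ and has leading term $\omega_\lambda$.

Let $\mathcal A$ be the union of thin annuli around the circles $\d D_i$. On the $i$-th annulus $w_i\neq0$. Applying $G_{48c_i(\lambda)}$ to $w_i$ and fixing the $z_i^j$, we obtain a Miura transformation
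$$G(\lambda)=u+H(\lambda;u),\qquad H=O(\epsilon^2),$$
which takes $\omega_\lambda$ to $Q_i(\lambda)$. It is holomorphic in $\lambda\in\mathcal A$ and uniformly Gevrey.

A holomorphic function $h$ on $\mathcal A$ splits uniquely as $h_++h_-$. Here $h_+$ extends into the discs, and $h_-$ extends to their exterior and vanishes at $\infty$. Consider the equation
\begin{equation}\label{birkhoff}
\eta=-\big[H(\lambda;u+\eta)\big]_- .
\end{equation}
It determines $\eta=\sum_{k\geq2}\epsilon^k\eta_k$ recursively, with $\deg\eta_k=k$. The Miura transformation $\Phi_-=u+\eta$ is holomorphic outside the discs and is the identity at $\lambda=\infty$. The transformation $\Phi_+=G\circ\Phi_-=u+[H(\lambda;u+\eta)]_+$ is holomorphic inside them.

Define $P_\lambda=\Phi_-^*\omega_\lambda$ outside the discs, and $P_\lambda=\Phi_+^*Q_i(\lambda)$ in $D_i$. The two definitions agree on $\mathcal A$. So $P_\lambda$ is a Poisson operator whose coefficients are entire in $\lambda$, and $P_\lambda/\lambda\to-\omega_1$ as $\lambda\to\infty$. By Liouville's theorem, $P_\lambda=P_2-\lambda\omega_1$.

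For the estimate, note that $h\mapsto h_-$ is a bounded operator on bounded holomorphic functions $\mathcal A\to B^n_\tau$, with a norm independent of $\tau$. Replace $u$ in \eqref{birkhoff} by an element $y$ of a small ball about $u_0$ in $B^n_\tau$. By Lemma \ref{gevrey}, the right-hand side is a contraction in $\eta$ when $\tau$ is small. Its fixed point is the formal solution evaluated at $y$, and it is bounded uniformly in $y$. Hence, for $\lambda\in\mathcal A$, the series $\Phi_-$ and $P_\lambda$ are Gevrey, and so is $P_2=P_\lambda+\lambda\omega_1$.

Finally, for $\lambda\in D_i$ the series $\xi^{-n}\Delta$ equals $w_i+12c_i(\lambda)\xi^2$ times an invertible series in $\xi$. Together with \eqref{wi} this gives $\lambda_i=u^i+3c_i(u^i)f^i\xi^2+O(\xi^4)$.
\end{proof}

The central invariants enter this construction only through the substitution $\epsilon^2\mapsto c_i(\lambda)\epsilon^2$ in the transition functions. This gives a passage from constant to arbitrary central invariants, of the kind asked for in \cite{AL}. The last step of the proof and the Miura invariance of $\lambda_i$ also give the following formula.

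\begin{proposition}\label{dispersion}
For every deformation of $\omega_\lambda$, the series $\lambda=\lambda_i(\xi,u)$ solves
$$w_i(\lambda,u)+12\,c_i(\lambda)\,\xi^2=0 .$$
If $c_i\equiv0$, then $\lambda_i=u^i$. Otherwise the inverse function
\begin{equation}\label{alphai}
\alpha_i(\lambda,u)=\frac{p_i(\lambda,u)}{\sqrt{-12c_i(\lambda)}}\qquad\text{satisfies}\qquad(\alpha_i,\alpha_i)=-\frac1{12c_i(\lambda)} .
\end{equation}
\end{proposition}

\paragraph{KdV and Camassa--Holm.} The pencil
\begin{equation}\label{kdvch}
P_\lambda=(u-\lambda)\d_x+\tfrac12u_x+3(a_0+a_1\lambda)\epsilon^2\d_x^3
\end{equation}
has $f=1$ and $c=a_0+a_1u$. For $a_1=0$ it is the KdV pencil. For $a_1\ne0$ it is the Camassa--Holm pencil, up to a shift of $u$ and $\lambda$. Its dispersion relation is rational in $\xi$.

\paragraph{Volterra.} With $T=e^{\epsilon\d_x}$, the Volterra pencil is
\begin{equation}\label{volterra}
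\begin{aligned}
P_1&=\tfrac1{2\epsilon}\,u(T-T^{-1})u,\\
P_2&=\tfrac1{8\epsilon}\,u\big[(1+T)u(1+T)-(1+T^{-1})u(1+T^{-1})\big]u .
\end{aligned}
\end{equation}
It is convergent, with $f=u^2$, $c=1/(12u)$ and $\lambda_1=u\cosh^2(\xi/2)$.

\section{Subfactorial deformations of Poisson pencils}\label{secmain}
In this section $P_\lambda$ is subfactorial on a polydisc $U$, and we set $\epsilon=1$. The $m$-th derivative of $P_\lambda(u)\psi$ at a constant $u$ is a multilinear operator with constant coefficients. By Cauchy's inequalities, its symbol is majorized by a constant times
$$\sum_k\|P_\lambda^{[k]}\|\,\frac{(|\xi_0|+\dots+|\xi_m|)^{k+1}}{(k+1)!}.$$
These symbols are therefore entire, and they are of exponential type if $P_\lambda$ is convergent. The corresponding operators act on exponential polynomials in $x$, and formal identities between them remain true there.

\paragraph{Spectral curves.} For fixed $u$, the coefficients of $\chi$ are meromorphic in $\xi\in\C$, and its zeros in $\lambda$ are distinct at $\xi=0$. So, outside a discrete set, $\chi=0$ is an unramified $n$-sheeted covering of the $\xi$-plane. Its components correspond to the irreducible factors of $\chi$, and each contains one of the germs $\lambda=\lambda_i(\xi,u)$.

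We discard the components $\lambda=u^i$ with $c_i\equiv0$, and call the others \emph{spectral curves}. We only consider $u$ such that $c_i(u^i)\ne0$ for the remaining $i$. Then $\lambda$ is non-constant on each spectral curve. Each curve is invariant under $\xi\mapsto-\xi$, because $\lambda_i$ is even.

\paragraph{Roots.} A \emph{root} is a germ of holomorphic function $\alpha(\lambda,u)$ with $\Delta(\lambda,\alpha,u)\equiv0$. It is \emph{moving} if $\d_\lambda\alpha\not\equiv0$. A point $(\lambda,u)$ is \emph{generic} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] Every zero of $\Delta(\lambda,\cdot,u)$ is the value of a root.
\item[(G2)] Take any polynomial over $\mathbb Q$ in $\lambda$, the $u^i$, the $f^i$, finitely many roots $\alpha$, their first derivatives, and the germs $\Delta_0(\alpha,u)$ and $\Delta_\xi(\lambda,\alpha,u)$. If it vanishes at the point, then it vanishes identically.
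\end{enumerate}
By the Weierstrass preparation theorem and second countability, the non-generic points lie in countably many local analytic hypersurfaces. Hence for almost every $u$, which we also call generic, all but countably many $\lambda$ give generic points.

Fix a generic point, and let $R=-R$ be the set of moving roots at it. If $\alpha\in R$, then $\Delta_0(\alpha,u)\ne0$, so $\alpha(\cdot,u)$ is a local inverse of $\lambda$ on a spectral curve. Since $\chi$ has no multiple factor, $\Delta_\xi\,\d_\lambda\alpha=-\Delta_\lambda\not\equiv0$. So $\alpha$ is a simple zero of $\Delta$, by (G2). The covector
\begin{equation}\label{dalpha}
d\alpha=-d\Delta/\Delta_\xi
\end{equation}
extends meromorphically to the spectral curve, and it is odd under $\xi\mapsto-\xi$. Its square is not identically zero, by \eqref{alphai}. Thus $(\alpha,\alpha)\neq0$. For $\alpha,\beta\in R$ we put
$$\langle\beta,\alpha\rangle=\frac{2(\beta,\alpha)}{(\alpha,\alpha)},\qquad s_\alpha\beta=\beta-\langle\beta,\alpha\rangle\alpha .$$

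\paragraph{The kernel.} For covectors $\varphi(x)$, $\psi(x)$ that do not depend on $u$, define
$$[\varphi,\psi]=\frac{\delta}{\delta u}\int\varphi\cdot P_\lambda\psi\,dx .$$
Let $\g$ be the space of exponential polynomials annihilated by $P_\lambda$ at the constant $u$. Let $\g_\xi$ be its part with exponent $\xi$. Then $\g_\xi\ne0$ only if $\xi$ is a zero of $\Delta$, and $\dim\g_\xi$ is the order of that zero. The constant covectors belong to $\g_0$. For $\alpha\in R$, the space $\g_\alpha$ is spanned by one vector $e_\alpha$.

\begin{lemma}\label{lie}
The space $\g=\bigoplus\g_\xi$ is a graded Lie algebra. For $\alpha\in R$ and a constant covector $h$,
$$[e_\alpha,e_{-\alpha}]=\kappa\,d\alpha\quad\text{with }\kappa\neq0,\qquad[h,e_\alpha]=g_\lambda(h,d\alpha)\,e_\alpha .$$
\end{lemma}
\begin{proof}
Write $P=P_\lambda$ and $\cP=\cP_\lambda$, and let $P'[v]$ be the derivative of $P$ in the direction $v$. The Jacobi identity for $P$ reads
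$$\int[\varphi,\psi]\cdot P\theta\,dx+\text{cyclic}=0 .$$
Its variational derivative in $\theta$ is
\begin{equation}\label{anchor}
P[\varphi,\psi]=P'[P\psi]\varphi-P'[P\varphi]\psi ,
\end{equation}
so $\g$ is closed under the bracket. Its variational derivative in $u$ says that $[[\varphi,\psi],\theta]+\text{cyclic}$ is a sum of terms linear in $P\varphi$, $P\psi$ or $P\theta$. So $\g$ is a Lie algebra. It is graded because the bracket at a constant $u$ has constant coefficients.

Write $e_\alpha=ae^{\alpha x}$ and $e_{-\alpha}=be^{-\alpha x}$. Then $\cP(\alpha)a=0$ and $b^T\cP(\alpha)=0$. Since $\alpha$ is a simple zero of $\det\cP$, the number $\kappa=b^T\cP_\xi(\alpha)a$ is nonzero. Differentiating $\cP(\alpha)a=0$ with respect to $u$, in a constant direction $v$, we get
\begin{equation}\label{kappa}
b^T(\d_v\cP)(\alpha)\,a=-\kappa\,\d_v\alpha .
\end{equation}
The left-hand side is $e_{-\alpha}\cdot P'[v]e_\alpha$. It differs from $[e_{-\alpha},e_\alpha]\cdot v$ by the $x$-derivative of a constant. This proves the first formula.

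We have $[h,e_\alpha]=\mu e_\alpha$ for some $\mu$, and hence $[xh,e_\alpha]=(\mu xa+a')e^{\alpha x}$ for some vector $a'$. Moreover $P(xh)$ is the constant vector $v=g_\lambda h$. Now \eqref{anchor}, with $\varphi=xh$ and $\psi=e_\alpha$, gives
$$\mu\,\cP_\xi(\alpha)a+\cP(\alpha)a'=-(\d_v\cP)(\alpha)a .$$
Multiplying by $b^T$ and using \eqref{kappa}, we find $\mu=\d_v\alpha=g_\lambda(h,d\alpha)$.
\end{proof}

The next lemma uses only that $\Delta$ has degree $n$ in $\lambda$.

\begin{lemma}\label{area}
Fix $u$, a closed disc $D$ in the $\lambda$-plane, and a non-constant holomorphic function $\alpha$ on $D$ without zeros. There is a constant $C$ with the following property. If $\gamma$ is holomorphic on $D$ and $\Delta(\lambda,\gamma+m\alpha,u)\equiv0$ for $m=0,\dots,N$, then
$$N^3\le C\big(N+\max_D|\gamma|\big)^2 .$$
In particular, $\gamma+m\alpha$ cannot be a zero of $\Delta$ for all $m\geq0$.
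\end{lemma}
\begin{proof}
If $\Delta_0(\xi,u)\ne0$, at most $n$ values of $\lambda$ solve $\Delta=0$. For each of them, at most one $m$ solves $\gamma(\lambda)+m\alpha(\lambda)=\xi$. So the functions $\gamma+m\alpha$ together take almost every value at most $n$ times. The area formula gives
$$\sum_{m=0}^N\int_D|\d_\lambda\gamma+m\,\d_\lambda\alpha|^2\le n\pi\big(\max_D|\gamma|+N\max_D|\alpha|\big)^2 .$$
Pointwise, $\sum_m|\d_\lambda\gamma+m\,\d_\lambda\alpha|^2\ge|\d_\lambda\alpha|^2\sum_m(m-N/2)^2\ge|\d_\lambda\alpha|^2N^3/12$.
\end{proof}

Let $V$ be the span of the covectors $d\alpha$, $\alpha\in R$, at the generic point. Let $\bar V$ be the quotient of $V$ by the kernel of $g_\lambda|_V$, and let $\bar\alpha$ be the class of $d\alpha$.

\begin{theorem}\label{rootsystem}
For $\alpha,\beta\in R$, the number $\langle\beta,\alpha\rangle$ is an integer and $s_\alpha\beta\in R$. The set $\bar R=\{\bar\alpha:\alpha\in R\}$ is a finite crystallographic root system in $\bar V$, possibly non-reduced.
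\end{theorem}
\begin{proof}
\emph{Root strings.} By (G1) and (G2), if $\g_{\beta+m\alpha}\neq0$, then the germ $\beta+m\alpha$ is a root. By Lemma \ref{area}, there are therefore integers $m_-<0<m_+$ with $\g_{\beta+m_\pm\alpha}=0$.

By Lemma \ref{lie}, the elements $e_{\pm\alpha}$ and $h_\alpha=2d\alpha/(\alpha,\alpha)$ span a copy of $\mathfrak{sl}_2$. The sum of the spaces $\g_{\beta+m\alpha}$ with $m_-<m<m_+$ is a finite-dimensional module over it, and $e_\beta$ has weight $\langle\beta,\alpha\rangle$. Hence this number is an integer, and $\beta-m\alpha$ is a root for every integer $m$ between $0$ and $\langle\beta,\alpha\rangle$.

\emph{The root $\gamma=s_\alpha\beta$ is moving.} We may assume that $k=\langle\beta,\alpha\rangle\ne0$. By (G2), the equality $2(\gamma,\alpha)=-k(\alpha,\alpha)$ holds identically. Suppose that $\gamma$ does not depend on $\lambda$. Then, for fixed $u$, the equality extends by \eqref{dalpha} to the whole spectral curve of $\alpha$. Under $\xi\mapsto-\xi$ its left-hand side is odd, while its right-hand side is even and nonzero. This is a contradiction.

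\emph{Finiteness.} We claim that
\begin{equation}\label{cartan}
0\le\langle\alpha,\beta\rangle\langle\beta,\alpha\rangle\le4 .
\end{equation}
Otherwise the form is nondegenerate on $\C\alpha\oplus\C\beta$, and $s_\alpha s_\beta$ acts on this plane with determinant $1$ and trace $\langle\alpha,\beta\rangle\langle\beta,\alpha\rangle-2$. So its eigenvalues are $q^{\pm1}$ with $|q|>1$, and its eigenvectors are isotropic. Write $\alpha=v_++v_-$ as a sum of eigenvectors. The roots $\gamma_j=(s_\alpha s_\beta)^j\alpha=q^jv_++q^{-j}v_-$ belong to $R$, and $\langle\gamma_j,\alpha\rangle=q^j+q^{-j}$.

Thus $\gamma_j$ begins a string of roots in the direction $\pm\alpha$, whose length is comparable to $|q|^j$. On a fixed small disc, $\max|\gamma_j|=O(|q|^j)$. Lemma \ref{area} gives $|q|^{3j}=O(|q|^{2j})$, which is false. This proves \eqref{cartan}.

The two factors in \eqref{cartan} are integers and vanish together, so $|\langle\beta,\alpha\rangle|\le4$. An element $\bar\beta$ is determined by these integers as $\bar\alpha$ runs through a basis of $\bar V$. Hence $\bar R$ is finite.
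\end{proof}

\begin{theorem}\label{trichotomy}
Let $P_\lambda$ be a subfactorial deformation of a semisimple Poisson pencil of hydrodynamic type. For almost every $u$, each irreducible factor of $\chi(\lambda,\xi,u)$ is of one of the following types.
\begin{enumerate}
\item \emph{Rational}: its coefficients are rational functions of $\xi$.
\item \emph{Trigonometric}: they are rational functions of $e^{a\xi}$ for some $a\neq0$.
\item \emph{Elliptic}: they are elliptic functions of $\xi$ with a common lattice.
\end{enumerate}
If $P_\lambda$ is convergent, every factor is rational or trigonometric.
\end{theorem}
\begin{proof}
Fix a generic $u$, and for the moment a generic $\lambda$. For $\alpha\in R$ put
\begin{equation}\label{Sigma}
\Sigma=\{\beta-\alpha:\ \beta\in R,\ \bar\beta=\bar\alpha\}.
\end{equation}
If $\bar\beta=\bar\beta'$, then $2\beta'-\beta=-s_{\beta'}\beta$ belongs to $R$. So $\Sigma$ contains $0$ and is symmetric about each of its points. Therefore it is invariant under translation by the group $\Gamma$ generated by $2\Sigma$.

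By (G2), evaluation at the generic point is injective on the group generated by $\Sigma$. It maps $\Gamma$ onto a discrete subgroup of $\C$, because $\alpha+\Gamma$ consists of zeros of the entire function $\Delta$. So $\Gamma$ has rank at most $2$, and $\Sigma$ consists of at most four cosets of $\Gamma$.

By Lemma \ref{area}, every $\delta\in\Gamma$ is independent of $\lambda$. Hence translation of $\xi$ by $\delta$ takes the spectral curve of a root $\beta\in\alpha+\Sigma$ to that of $\beta+\delta$. There are at most $n$ spectral curves, so a subgroup of finite index in $\Gamma$ preserves each of these curves.

Now let $\chi_0$ be the irreducible factor defining a spectral curve $Z$. Let $L$ be the group of translations of $\xi$ that preserve $Z$. It is the group of common periods of the coefficients of $\chi_0$, and it is discrete. Since $\bar R$ is finite, we have proved the following: for all but countably many $\lambda$, the curve $Z/L$ has finitely many points over $\lambda$.

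If $L$ has rank $2$, then $\chi_0$ is elliptic. Otherwise $\C/L$ is a sphere with one or two punctures. Fix a puncture, and let $\Omega_k$ be the open set of values taken by $\lambda$ on $Z/L$ over its punctured $1/k$-neighbourhood. If all the $\Omega_k$ were dense, Baire's theorem would give uncountably many values taken infinitely often. So some $\Omega_k$ misses a disc about a point $\lambda_0$. The symmetric functions of $1/(\lambda-\lambda_0)$, over the sheets of $Z$, are then bounded near the puncture. Hence the coefficients of $\chi_0$ are meromorphic there, and $\chi_0$ is rational or trigonometric.

Finally, if $P_\lambda$ is convergent, then $\Delta$ is of exponential type in $\xi$. It has $O(r)$ zeros in $|\xi|<r$, which excludes rank $2$.
\end{proof}

\begin{corollary}\label{continuation}
For generic $u$ there is a finite set $E\subset\C$ such that every moving root $\alpha(\cdot,u)$ continues analytically along every path in $\C\setminus E$. After an arbitrarily small perturbation of the path, it continues as a root, that is, as a germ in $(\lambda,u)$.
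\end{corollary}
\begin{proof}
By Theorem \ref{trichotomy}, $Z/L$ extends to a compact Riemann surface on which $\lambda$ is meromorphic. So $\lambda$ is an unramified covering over the complement of a finite set, which we take to contain the images of the punctures. For the second claim, avoid the discrete set where $\Delta_\xi=0$ and apply the implicit function theorem.
\end{proof}

By \eqref{alphai} and \eqref{dalpha}, $c_i$ then continues meromorphically along all such paths. So, for every $\omega_\lambda$, a central invariant with a natural boundary makes the class factorially divergent.

\section{Deformations of scalar and of exact Poisson pencils}\label{secexact}
A linear change of the basis $(P_1,P_2)$ acts on $\lambda$ and on the canonical coordinates by one M\"obius transformation. It preserves convergence.

\begin{theorem}\label{scalar}
Let $n=1$ and $c\not\equiv0$. A Miura class is convergent if and only if, after a linear change of the basis $(P_1,P_2)$ and a rescaling of $\epsilon$, it is the class of the KdV or Camassa--Holm pencil \eqref{kdvch}, or of the Volterra pencil \eqref{volterra}.
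\end{theorem}
\begin{proof}
These pencils are convergent. Conversely, take a convergent representative. Write $\chi=\lambda-\Lambda(\xi,u)$, where $\Lambda$ is meromorphic and even in $\xi$.

\emph{The roots.} Choose a generic point with $\lambda\notin E$. Here $\bar V$ is the cotangent line, so $\bar R$ is $\{\pm d\alpha\}$ or $\{\pm d\alpha,\pm2d\alpha\}$ for some $\alpha\in R$. Suppose that $d\beta=2d\alpha$ with $\beta\in R$. Then $(\beta,\beta)=4(\alpha,\alpha)$ identically. There is only one spectral curve, so some loop in $\C\setminus E$ continues $\alpha$ to $\beta$. By Corollary \ref{continuation}, the same loop continues $\beta$ to a root $\gamma\in R$, and $(\gamma,\gamma)=16(\alpha,\alpha)$. This is impossible.

Hence $R=\pm(\alpha+\Sigma)$, with $\Sigma$ as in \eqref{Sigma}. The elements of $\Sigma$ are independent of $u$ by (G2), and independent of $\lambda$ because $2\Sigma\subset\Gamma$. So they are constants. Since the pencil is convergent, they generate a group $a\Z$, possibly zero. Since $\Sigma$ is invariant under $2a\Z$, we have $\Sigma=a\Z$.

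\emph{The dispersion relation.} Put
$$z=\nu^{-2}\sinh^2(\nu\xi),\quad\nu=\pi\sqrt{-1}/a\quad(a\ne0),\qquad\qquad z=\xi^2,\quad\nu=0\quad(a=0).$$
The identity $\Lambda(\alpha+a,u)=\lambda=\Lambda(\alpha,u)$ shows that $a$ is a period of $\Lambda$ for \emph{all} $u$. For our generic $u$, the function $\Lambda$ is rational in $z$ by Theorem \ref{trichotomy}. Choosing $\lambda$ different from its value at $z=\infty$, we see from $R=\pm\alpha+a\Z$ that it has degree one. In particular its group of periods is exactly $a\Z$.

It follows that $a\Z$ is the same for all generic $u$. Since $\Lambda=u+3cf\xi^2+\dots$, the dispersion relation becomes, after shrinking $U$,
$$z=\frac{\lambda-u}{\ell},\qquad\ell=A(u)-B(u)\lambda,\qquad\ell|_{\lambda=u}=3cf\neq0 .$$
Put $m=\ell+\nu^2(\lambda-u)$ and $q=\ell+(\lambda-u)\d_u\ell$. From $(dz/d\xi)^2=4z(1+\nu^2z)$ and $\d_uz=-q/\ell^2$ we get
$$(\d_u\alpha_1)^2=\frac{q^2}{4\ell^2m\,(\lambda-u)} .$$
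So \eqref{alphai} reads
\begin{equation}\label{separation}
3\,c(\lambda)\,f(u)\,q^2=\ell^2m .
\end{equation}
Regard $\ell$, $m$, $q$ as forms of degrees $1$, $1$, $2$ on the $\lambda$-sphere. Their zeros transform covariantly under changes of basis; indeed $q$ is, up to sign, the Wronskian in $u$ of $\lambda-u$ and $\ell$. By \eqref{separation}, the divisor of $\ell^2m/q^2$ does not depend on $u$. Its only point of odd order is the zero of $m$, which is therefore constant.

\emph{The case $\nu\ne0$.} The zeros of $\ell$ and $m$ are distinct. If the zero of $\ell$ moved with $u$, it would have to be a zero of $q$. It would then be a zero of $\d_u\ell$, and so it would not move. Thus both zeros are constant, and we send them to $\infty$ and $0$ respectively. Then $\ell=\nu^2u$ and $m=q=\nu^2\lambda$, and \eqref{separation} gives $3\lambda c(\lambda)f(u)=\nu^2u^2$. So $f$ is proportional to $u^2$, and $c$ to $1/\lambda$. Up to scaling, these are the data of \eqref{volterra}.

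\emph{The case $\nu=0$.} Now $m=\ell$, so $\ell=K(u)\ell_0(\lambda)$ and $q=\ell_0\,(K+(\lambda-u)K')$. By \eqref{separation}, the zero of the second factor of $q$ is constant too. Sending it to $\infty$, we get $K'=0$ and $q=\ell$. Then $3c(\lambda)f(u)=\ell(\lambda)$. So $f$ is constant and $c$ is affine, as in \eqref{kdvch}.

In both cases the Miura class is determined by $f$ and $c$.
\end{proof}

We turn to exact pencils, those for which ${\rm Lie}_e\omega_1=0$ and ${\rm Lie}_e\omega_2=\omega_1$ for some vector field $e$. By \cite{FL}, this means that $e=\sum_j\d/\d u^j$ and $e(f^i)=0$ for all $i$.

\begin{theorem}\label{exact}
Let $\omega_\lambda$ be exact, and suppose that one central invariant $c_i$ is a polynomial of degree greater than $n$. Then the Miura class is factorially divergent.
\end{theorem}
\begin{proof}
Suppose that there is a subfactorial representative, and let $u_0$ be generic. Exactness gives $g_{\lambda+s}(u+se)=g_\lambda(u)$. By the uniqueness in Lemma \ref{local},
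$$w_i(\lambda,u_0+se)=w_i(\lambda-s,u_0)\qquad\text{for small }s.$$
Slit the $\lambda$-plane along disjoint rays that start at the points of $E\setminus\{u_0^i\}$ and avoid $u_0^i$. By Corollary \ref{continuation}, the function $w_i(\cdot,u_0)=-12c_i\alpha_i^2$ extends holomorphically to the slit plane $\Omega$.

Choose a small $s$ such that every zero of $c_i$ lies in $\Omega+s$ and is not a zero of $w_i(\lambda-s,u_0)$. The function
$$W(\lambda)=-\frac{w_i(\lambda-s,u_0)}{12c_i(\lambda)}$$
has $\deg c_i$ poles in $\Omega+s$, counted with multiplicity. So it takes every large value $\xi^2$ at $\deg c_i$ or more distinct points. By Proposition \ref{dispersion} and analytic continuation, all these points solve $\Delta(\lambda,\xi,u_0+se)=0$. For general $\xi$ this equation has $n$ solutions. Hence $\deg c_i\le n$.
\end{proof}

\paragraph{The $r$-KdV-CH hierarchy.} The first two Hamiltonian structures of this hierarchy form a pencil of third order differential operators in $n=r$ components. Its dispersionless limit is exact, and its central invariants are given by an arbitrary polynomial of degree at most $r$; see \cite{CLZ,AL}. So the bound in Theorem \ref{exact} is sharp for every $n$. Beyond degree $n$, all the normal forms of \cite{AL} are factorially divergent series.

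\section{Deformations of the pencil of a Frobenius manifold}\label{secfrob}
Let $g_1$ and $g_2$ be the metric and the intersection form of a Frobenius manifold, near a point with distinct canonical coordinates. The \emph{topological deformation}, or Dubrovin--Zhang pencil, is the class with $c_i=1/24$ for all $i$.

The functions $p_i$ of Lemma \ref{local} are periods of the Frobenius manifold. Continue them to a common value of $\lambda$ along a distinguished system of paths, and choose their signs suitably. Then the monodromy around $u^i$ is $dp_j\mapsto dp_j-(S+S^T)_{ij}\,dp_i$, where $S$ is the Stokes matrix. This is proved in \cite[Lecture 5]{Du}, and in \cite{Gu} without any nondegeneracy assumption. By Lemma \ref{local}, the same monodromy is the orthogonal reflection in $dp_i$. Therefore
\begin{equation}\label{gram}
2(p_i,p_j)=(S+S^T)_{ij}.
\end{equation}

\begin{theorem}\label{stokes}
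Consider a deformation of the pencil of a semisimple Frobenius manifold, with no central invariant identically zero. If its class is not factorially divergent, then $S+S^T$ is real and positive semidefinite, and $S_{ij}^2\in\{0,1,2,3,4\}$.
\end{theorem}
\begin{proof}
Take a subfactorial representative and a generic $u$. By Corollary \ref{continuation}, the roots $\alpha_i$ of \eqref{alphai} continue along the distinguished paths, slightly perturbed, to elements of $R$ at a generic $\lambda$. Along the way $d\alpha_i$ stays proportional to $dp_i$. By \eqref{gram}, $S+S^T$ is the Gram matrix of multiples of the roots $\bar\alpha_i$, normalized to have square $2$.

By Theorem \ref{rootsystem}, $\bar R$ is a finite crystallographic root system. Its irreducible components are orthogonal for $g_\lambda$. On each of them $g_\lambda$ is invariant under the Weyl group, so it is a nonzero multiple of the usual positive definite form. Hence the Gram matrix is real and positive semidefinite. For $i<j$ we have $S_{ij}^2=\langle\alpha_i,\alpha_j\rangle\langle\alpha_j,\alpha_i\rangle$, and \eqref{cartan} applies.
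\end{proof}

\begin{corollary}\label{fano}
Let $X$ be a Fano manifold of positive dimension whose big quantum cohomology is convergent and semisimple on an open set. Its topological deformation is convergent if $X=\mathbb P^1$, and factorially divergent otherwise. If $\dim X\geq2$, the same divergence holds for any central invariants none of which is identically zero.
\end{corollary}
\begin{proof}
For $\mathbb P^1$ the class contains the pencil of the Toda lattice \cite{DZ2}, which consists of difference operators and is convergent.

Let $\dim X\ge2$. The matrix $M=S^{-1}S^T$ is conjugate to the monodromy of the quantum connection at its regular singular point, or to the inverse of that monodromy \cite{Du}. The monodromy is $\pm\exp(2\pi\sqrt{-1}\,c_1(X)\cup)$. Since $c_1(X)^2\ne0$, the matrix $M$ has a Jordan block of size at least $3$.

On the other hand, $M$ preserves the form $S+S^T$ and acts as $-1$ on its kernel. If this form were real and positive semidefinite, $M$ would be orthogonal, and hence diagonalizable, on the quotient by the kernel. Its Jordan blocks would then have size at most $2$. So Theorem \ref{stokes} gives factorial divergence.
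\end{proof}

In particular, for $\mathbb P^N$ with $N\ge2$ the topological deformation has a representative of size at most $C^{k+1}k!$, and no Miura transformation improves this rate.

\begin{corollary}\label{sing}
The topological deformation of the Frobenius manifold of an isolated hypersurface singularity is convergent if and only if the singularity is simple. It is factorially divergent unless the singularity is simple or simple elliptic.
\end{corollary}
\begin{proof}
For a simple singularity the class contains the Drinfeld--Sokolov pencil of the same $ADE$ type \cite{DLZ2}, which is polynomial in $\epsilon$.

In general, $-(S+S^T)$ is the intersection matrix of a distinguished basis of vanishing cycles, for a stabilization whose number of variables is $3$ modulo $4$. This matrix is semidefinite only for simple and simple elliptic singularities \cite{AGV}. So Theorem \ref{stokes} gives the second claim.

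For a simple elliptic singularity we use two known facts. First, the vanishing cycles form one orbit of the reflection group, and this orbit is invariant under translation by the radical $\Z^2$ of the Milnor lattice \cite{Sa}. Second, up to a common factor, the $p_i$ are the periods of the primitive form over the basic vanishing cycles, and its periods over the radical form the lattice of an elliptic curve \cite{MR}. Since all $c_i$ are equal, Theorem \ref{rootsystem} shows that the values of $R$ contain a coset of a lattice of rank $2$. This is impossible when $\Delta$ is of exponential type.
\end{proof}

\section{Conclusions}\label{conclusions}
Holomorphic deformations of a semisimple pencil of hydrodynamic type can always be chosen to grow at most factorially. They can do better only if they carry a crystallographic root system and have a rational, trigonometric or elliptic dispersion relation. This condition decides convergence for scalar pencils and, for the topological deformation, for Fano manifolds and singularities.

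Three questions are left open. For general pencils with $n\ge2$ we have only necessary conditions, and we do not know whether every rational or trigonometric dispersion relation satisfying Theorem \ref{rootsystem} has a convergent representative. We also do not know whether the elliptic case occurs for a subfactorial pencil; the simple elliptic singularities are natural candidates. Finally, the Gevrey bound gives the series of Theorem \ref{existence} a convergent Borel transform, and it would be interesting to know in which directions it is summable.

\end{document}
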